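\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\flb}{\overline{\mathbb F}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\La}{\Lambda}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}

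\begin{document}

\title[Modular Kazhdan--Laumon representations]
{Modular and integral Kazhdan--Laumon representations and a trace formula for Radon transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kazhdan and Laumon proposed to obtain representations of a finite reductive group $G(\fq)$ from sheaves on the basic affine space, by twisting Frobenius with an intertwining functor. Braverman and Polishchuk identified a version of these representations for $\qlb$-coefficients and quasi-regular torus characters. They also described an explicit isomorphism with Deligne--Lusztig cohomology, assuming a trace formula.

We determine their representations for all torus characters, allowing coefficients in $\flb$, in an $\ell$-adic integer ring, or in a finite local ring. Over a field the representations are semisimple, and they are irreducible whenever $G$ has connected centre. On partial flag varieties the same construction gives every irreducible representation of $GL_n(\fq)$, ordinary or $\ell$-modular. The proof uses a trace formula for Radon transformations, which also makes the explicit isomorphism unconditional. The trace formula conjectured by Braverman and Polishchuk for general kernels turns out to be false.
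\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}
Throughout, $G$ is a connected reductive group over a finite field $\fq$ of characteristic $p$. Varieties are taken over $\overline{\mathbb F}_q$. We write $F$ for Frobenius, $G^F=G(\fq)$, and $\lambda(g)=g^{-1}F(g)$ for the Lang map. Fix a Borel subgroup $B=TU$, with $B$ and $T$ stable under $F$. Let $W$ be the Weyl group, and let $\dot y$ denote a representative of $y\in W$.

Let $\ell\ne p$ be a prime. The \emph{coefficient ring} $\La$ is $\qlb$, or $\flb$, or the ring of integers $\cO$ of a finite extension of $\mathbb Q_\ell$, or a finite commutative local ring of residue characteristic $\ell$. We assume that its residue field $\kappa$ contains a primitive $p$-th root of unity, and we fix a nontrivial character $\fq\to\La^\times$.

Complexes of sheaves are bounded and constructible. They have finite Tor-dimension, except for some auxiliary ones in \S\ref{ss:span}. Tate twists are trivialized, and $D$ is Verdier duality. A complex is \emph{glued} from given objects if it is a finite successive extension of them. No shifts are allowed here unless they are mentioned.

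\subsection{Deligne--Lusztig representations}
Let $w\in W$ and put $F_w=w\circ F$. A character $\theta:T^{F_w}\to\La^\times$ defines a rank one local system $\cF_\theta$ on the Deligne--Lusztig variety $X_w$, see \cite{DL}. When $\La$ is a field we put
\[
R_{\theta,w}=\sum_i(-1)^iH^i_c(X_w,\cF_\theta).
\]
This virtual representation of $G^F$ commutes with reduction modulo $\ell$. It is dual to $R_{\theta^{-1},w}$, so it does not change if compact supports are dropped.

The character $\theta$ also defines a Kummer sheaf on $T$. We call $\theta$ \emph{quasi-regular over $\kappa$} if the reduction of this sheaf to $\kappa$ is nonconstant on every coroot.

\subsection{Kazhdan--Laumon representations}
The space of functions on $(G/U)(\fq)$ is the Grothendieck group of Weil sheaves on $G/U$ modulo the radical of a trace pairing. Kazhdan and Laumon \cite{KL} suggested that twisting Frobenius by a Fourier transformation attached to $w$ should produce the other series of representations. They worked in a glued category. That category can have infinite cohomological dimension, by the appendix to \cite{Po}. Morton-Ferguson \cite{MF} showed that the construction is nevertheless well defined for every character.

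Braverman and Polishchuk \cite{BP} used instead a subcategory $\cD^0$ of sheaves on $G/U$, and obtained representations $V_{\theta,w}$. Their main theorem says that $V_{\theta,w}$ is finite-dimensional and that, for quasi-regular $\theta$, its character is given by a character sheaf. In that case $V_{\theta,w}=\pm R_{\theta,w}$, and this is irreducible if $\theta$ is regular. They also defined a map to the cohomology of $X_w$, and showed that it induces an isomorphism provided that a certain trace formula holds.

These results all have coefficients of characteristic zero. The proof in \cite{BP} divides by $|G^F|$ and $|T^{F_w}|$ and compares representations by counting endomorphisms, so it does not apply when $\ell$ divides $|G^F|$. The definition of $V_{\theta,w}$ does make sense over any $\La$ (see \S\ref{ss:def}), and we prove the following. As usual, an irreducible module is \emph{generic} if it has a nonzero vector on which $U^F$ acts by a nondegenerate character.

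\begin{Thm}\label{T:intro}
Let $\La$, $w$ and $\theta$ be arbitrary.

1) $V_{\theta,w}$ is canonically a nonzero subquotient of $H^{l(w)}(X_w,\cF_\theta)$. It is the whole of this module if $\theta$ is quasi-regular over $\kappa$.

2) If $\La$ is a field, $V_{\theta,w}$ is the direct sum of the generic composition factors of $H^*(X_w,\cF_\theta)$. If moreover the centre of $G$ is connected, $V_{\theta,w}$ is absolutely irreducible.

3) Over $\qlb$ or $\flb$, every generic irreducible representation of $G^F$ is a direct summand of some $V_{\theta,w}$.
\end{Thm}

The subquotient is described in Theorem \ref{T:main}. There is no restriction on $p$, $q$ or $\ell\neq p$.

One can replace $B$ by a parabolic subgroup $P$, and so take forms of degenerate principal series. For $GL_n$ this removes the restriction to generic representations.

\begin{Thm}\label{T:gl}
Let $G=GL_n$ with its split structure, and let $\La=\qlb$ or $\flb$. The Kazhdan--Laumon representation attached to any triple $(P,w,\theta)$ is irreducible. Every irreducible representation of $GL_n(\fq)$ over $\La$ is obtained in this way.
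\end{Thm}

For other groups we do not construct the nongeneric irreducible modules.

\subsection{The method}
Whittaker sheaves give nonzero vectors in $V_{\theta,w}$, as in \cite[\S5.1]{BP}. Once these vectors are known to generate, irreducibility follows as in James's submodule theorem \cite{Ja}. We prove generation in two steps. A trace formula shows that the pairing of two sheaves depends only on their classes in the cohomology of $X_w$. A vanishing theorem then shows that these classes lie in the submodule generated by Whittaker vectors.

The first step uses functoriality of traces of kernels, as in \cite{LZ,PS}. Categorical traces are applied to Deligne--Lusztig theory over $\qlb$ in \cite{GRV}. The second step combines two known ideas. One is induction on the length of a Weyl group element, as in \cite{BR}. The other is the use of standard and costandard filtrations to bound cohomology from both sides, as in the theorem of Eteve \cite{Et2} and Zhu \cite{Zhu} that tilting sheaves give projective representations.

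\subsection{Contents}
Section \ref{S:radon} treats Radon transformations and Whittaker sheaves. Section \ref{S:state} contains the definition of the representations and the precise form of the main theorem. In Section \ref{S:trace} we prove the trace formula and give counterexamples to the conjecture of \cite[\S6.3]{BP}. The vanishing theorem is proved in Section \ref{S:van}, and the main results are deduced in Section \ref{S:proof}.

\section{Radon transformations and Whittaker sheaves}\label{S:radon}

\subsection{Twisted sheaves and kernels}
A \emph{Kummer sheaf} on a torus is the rank one local system attached to a character of the kernel of an isogeny of degree prime to $p$. Let $P\supset B$ be a parabolic subgroup, and put $Z=P/[P,P]$. A \emph{twist} is the pull-back $\cL$ to $P$ of a Kummer sheaf on $Z$.

Let $\cD_\cL(G/P)$ be the derived category of right $(P,\cL)$-equivariant complexes on $G$. Locally on $G/P$ these are ordinary complexes on $G/P$, and perversity refers to $G/P$. The tensor product of two objects with inverse twists is an ordinary complex on $G/P$.

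We write $\int_yA(x,y)$ for direct image with compact supports along the variable $y$. Identities in this notation are compositions of base change and projection formula isomorphisms. For complexes on $G$ put
\[
(A\star C)(g)=\int_{h\in G}A(h)\otimes C(h^{-1}g).
\]
A \emph{kernel} is a complex $K$ on $G$ that is $P\times P$-equivariant, with a left twist $\cL$ and a right twist $\cL'$. It defines a functor $\cD_\cL(G/P)\to\cD_{\cL'}(G/P)$ by
\[
(A*K)(g)=\int_{h\in G/P}A(h)\otimes K(h^{-1}g).
\]
This functor commutes with left translations. The unit kernel $\delta$ is the sheaf $\cL$ on $P$, extended by zero.

\subsection{Radon transformations}
Let $P=B$. For $y\in W$, the cell $ByB$ carries an equivariant rank one local system with left twist $\cL$ and right twist $y^*\cL$. Place it in degree $-l(y)$, and let $\Delta_y$ and $\nabla_y$ be its $!$- and $*$-extensions to $G$. The functors $A\mapsto A*\Delta_y$ are the Radon transformations of \cite{BP}.

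We omit twists from the notation, so a symbol may carry different twists at different places in a formula. The next lemma is standard; compare \cite{LY}.

\begin{Lem}\label{L:braid}
1) If $l(xy)=l(x)+l(y)$, then $\Delta_x*\Delta_y\simeq\Delta_{xy}$ and $\nabla_x*\nabla_y\simeq\nabla_{xy}$. The kernels $\Delta_y$ and $\nabla_{y^{-1}}$ are mutually inverse.

2) Let $x,y$ be arbitrary, and let $xy=s_1\cdots s_m$ be a reduced expression. Then $\nabla_x*\Delta_y\simeq C_1*\dots*C_m$, where each $C_i$ is $\Delta_{s_i}$ or $\nabla_{s_i}$. Any such product is supported on the closure of $BxyB$ and agrees with $\Delta_{xy}$ on $BxyB$.

3) If $\cL\otimes\kappa$ is nonconstant on the coroot of a simple reflection $s$, then $\Delta_s=\nabla_s$.
\end{Lem}

\begin{proof}
When lengths add, $BxB\times^BByB\to BxyB$ is an isomorphism. This gives the first two formulas and the last assertion of 2). It also reduces invertibility to a simple reflection $s$.

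The stalk of $\Delta_s*\nabla_s$ or $\nabla_s*\Delta_s$ at $1$ is $R\Gamma_c(\mathbb A^1,\La)[2]=\La$. The stalk at $\dot s$ is the cohomology of $\mathbb P^1$ with coefficients in a shifted Kummer sheaf on $\mathbb G_m$, extended by $!$ at one end and by $*$ at the other. This cohomology is zero, which proves 1).

By 1), $\nabla_x\simeq C_1*\nabla_{s_1x}$, where $C_1=\nabla_{s_1}$ if $s_1x<x$ and $C_1=\Delta_{s_1}$ otherwise. So 2) follows by induction on $m$. In 3), the local monodromy along the boundary of $BsB$ is nontrivial over $\kappa$, so the two extensions agree.
\end{proof}

\subsection{The two cases}
We treat two situations together.
\begin{itemize}
\item[(A)] $G$ is arbitrary, $P=B$, and $w\in W$ is arbitrary.
\item[(B)] $G=GL_n$ is split, $P\supset B$ is arbitrary, and $w(J)=J$, where $J$ is the set of simple roots of the Levi subgroup of $P$.
\end{itemize}
In case (A) put $J=\emptyset$. In both cases let $d=l(w)$, and let $\pi:G/B\to G/P$ be the projection.

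Define $\Delta_w^P$ and $\nabla^P_w$ as above, using $PwP$. Since $w(J)=J$, the maps $BwB/B\to PwP/P$ and $B\backslash BwB\to P\backslash PwP$ are isomorphisms. Hence, for $K=\Delta_{w^{\pm1}}$ or $\nabla_{w^{\pm1}}$,
\begin{equation}\label{E:partial}
\pi_!(A*K)\simeq\pi_!A*K^P,\qquad \pi^*A*K\simeq\pi^*(A*K^P).
\end{equation}
Apply the second formula twice, starting from the unit kernel. It shows that both products of $\Delta^P_w$ and $\nabla_{w^{-1}}^P$ are rank one sheaves on $P$ in degree zero. So these two kernels are mutually inverse. We now drop the superscript $P$.

\subsection{Whittaker sheaves}\label{ss:whit}
Let $I$ be a set of simple roots, $Q\supset B$ its parabolic subgroup, and $U_Q$ the unipotent radical of $Q$. Let $U_I^-$ be generated by the negative root subgroups of the Levi subgroup of $Q$. Then $U'=U_I^-U_Q$ is a maximal unipotent subgroup of $G$.

Consider homomorphisms $\psi:U'\to U_I^-\to\mathbb G_a$ that are linear combinations, with nonzero coefficients, of the coordinates attached to the roots $-\alpha$, $\alpha\in I$. They form one orbit under $T$. Let $\cA_\psi$ be the pull-back of the Artin--Schreier sheaf.

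If $I$ is $F$-stable, let $\Psi_I$ be the set of those $\psi$ that are defined over $\fq$. Note that $\Psi_I=-\Psi_I$. For $\psi\in\Psi_I$, let $\chi_\psi$ be the trace function of $\cA_\psi$ and put
\[
e_\psi=|U'^F|^{-1}\sum_{u\in U'^F}\chi_\psi(u)\,u .
\]

A $U'$-orbit on $G/P$ is \emph{relevant} if $\psi$ is trivial on its stabilizers. A left $(U',\cA_\psi)$-equivariant complex vanishes on all other orbits. The orbit of $\dot yP$ is relevant exactly when $y^{-1}(I)$ consists of positive roots outside the span of $J$. So the relevant orbits are given by the minimal representatives $y$ of those double cosets $W_IyW_J$ for which $W_I\cap yW_Jy^{-1}=1$.

In case (B), the \emph{type} of a set of simple roots is the partition formed by the block sizes of its Levi subgroup. Let $\mu$ be the transpose of the type of $J$. The double cosets just described correspond to matrices of zeros and ones whose row and column sums are the block sizes of $I$ and $J$. By the Gale--Ryser theorem, there is exactly one relevant orbit if $I$ has type $\mu$. There is none if the type of $I$ strictly dominates $\mu$.

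Unless stated otherwise, \emph{$I$ is the set of all simple roots in case (A), and a fixed set of type $\mu$ in case (B)}. We put $\Psi=\Psi_I$. There is then a unique relevant orbit $U'\dot xP/P$, with $x$ minimal in $W_IxW_J$. In case (A), $x=1$.

The \emph{Whittaker sheaf} $\cW=\cW_\psi\in\cD_\cL(G/P)$ is the equivariant rank one local system on this orbit, shifted by the dimension of the orbit and extended by zero. Define $\cW^0=\cW_\psi^0$ on $G/B$ in the same way, using the orbit $U_I^-B/B$. For $y$ minimal in $W_Iy$, the complex $\cW^0*\Delta_y$ is the analogous sheaf on $U'\dot yB/B$, because $Q\times^BByB\to QyB$ is an isomorphism.

\begin{Prop}\label{P:whit}
1) $\cW^0*\Delta_z\simeq\cW^0\simeq\cW^0*\nabla_z$ for $z\in W_I$. This holds for every $I$.

2) $\cW*\Delta_w\simeq\cW\simeq\cW*\nabla_w$.
\end{Prop}

\begin{proof}
1) It suffices to treat $\Delta_s$ for a simple reflection $s\in W_I$. The complex $\cW^0*\Delta_s$ is equivariant and supported on $Q/B$, where only $U_I^-B/B$ is relevant. Its stalk at $1$ is $R\Gamma_c(\mathbb G_m,\mathcal E)[\dim U_I^-+1]$, where $\mathcal E$ is the product of a Kummer sheaf and a nontrivial Artin--Schreier sheaf. This stalk is $\La[\dim U_I^-]$.

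2) The map $\pi$ sends $U'\dot xB/B$ isomorphically onto the relevant orbit, so $\cW=\pi_!(\cW^0*\Delta_x)$. If a kernel $C$ is supported on cells $y<x$, then $\pi_!(\cW^0*C)$ is supported on irrelevant orbits and vanishes. Therefore
\begin{equation}\label{E:anyC}
\cW\simeq\pi_!(\cW^0*C_x)
\end{equation}
for every product $C_x$ of factors $\Delta_s,\nabla_s$ along a reduced expression of $x$.

Since $w$ normalizes $W_J$, uniqueness of the double coset gives $xw\in zxW_J$ for some $z\in W_I$. Both $xw$ and $zx$ send $J$ to positive roots, so $xw=zx$. Also $l(zx)=l(z)+l(x)$. By \eqref{E:partial}, \eqref{E:anyC}, Lemma \ref{L:braid}(2) and part 1),
\[
\cW*\Delta_w\simeq\pi_!(\cW^0*\nabla_x*\Delta_w)\simeq\pi_!(\cW^0*C_z*C_x)\simeq\cW.
\]
Replacing $w$ by $w^{-1}$ and inverting gives the assertion for $\nabla_w$.
\end{proof}

\subsection{The category $\cD^0$}

\begin{Def}
$\cD^0_\cL\subset\cD_\cL(G/P)$ is the full subcategory of objects $A$ such that $A*K=0$ for every kernel $K$ with coefficients in $\kappa$ that satisfies $\cW*K=0$.
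\end{Def}

This category is stable under left translations. It does not depend on $\psi$, and it contains all the $\cW_\psi$.

\begin{Lem}\label{L:zero}
Consider case (A).

1) If $\cL\otimes\kappa$ is nonconstant on every coroot, then $\cW*K=0$ implies $K=0$ for kernels over $\kappa$. Hence $\cD^0_\cL=\cD_\cL(G/B)$.

2) Let $G$ be semisimple and simply connected, and let $\La$ be a field. For a simple reflection $s$, let $\pi_s:G/B\to G/P_s$ be the corresponding $\mathbb P^1$-fibration. Then $A\in\cD_\cL^0$ if and only if $\pi_{s!}(A*\Delta_y)=0$ whenever $y^*\cL$ is constant on the coroot of $s$.
\end{Lem}

\begin{proof}
The functor $K\mapsto\cW*K$ sends every $\Delta_y$ and $\nabla_y$ to the perverse sheaf $\cW$, so it is t-exact. If it kills $K$, it kills every perverse constituent $IC_y$ of $K$.

Choose a reduced expression of such a $y$. If Lemma \ref{L:braid}(3) applied to every factor, we would have $IC_y=\Delta_y$, which does not kill $\cW$. This proves 1).

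In 2), write $y=zsy_1$, where $s$ is the first factor to which Lemma \ref{L:braid}(3) does not apply. Left convolution with $\Delta_z=\nabla_z$ is a t-exact equivalence, by Artin's theorem on affine morphisms. Hence $IC_y=\Delta_z*IC_{sy_1}$. The sheaf $IC_{sy_1}$ is left $P_s$-equivariant, so $A*IC_y$ vanishes if $\pi_{s!}(A*\Delta_z)$ does. Thus the stated condition is sufficient. It is necessary because $\cW*\Delta_y*IC_s=0$ for the pairs $(y,s)$ in question.
\end{proof}

Part 2) shows that $\cD^0_\cL$ is the category used in \cite[\S2.3]{BP}. The condition there is that the integrals of all transforms of $A$ over the fibres $\mathbb A^2\setminus0$ of $G/U\to G/[P_s,P_s]$ vanish. For a twist that is nonconstant on the coroot this is automatic. Otherwise the integral is the cone of a degree two operator on a stalk of $\pi_{s!}$, and it vanishes exactly when that stalk does. On objects satisfying the condition, the Fourier and Radon transformations agree.

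\section{Kazhdan--Laumon representations: statement of the results}\label{S:state}

\subsection{Definition of the representations}\label{ss:def}
In both cases $F_w$ acts on the torus $Z$. Fix a character $\theta:Z^{F_w}\to\La^\times$. Let $\cL$ be the Kummer sheaf with $F_w^*\cL\simeq\cL$ and trace function $\theta$. Put
\[
\Phi(A)=F^*(A*\Delta_w),\qquad \Phi'(A')=F^*(A'*\nabla_w).
\]
These are autoequivalences of $\cD_\cL(G/P)$ and $\cD_{\cL^{-1}}(G/P)$, and Verdier duality exchanges them.

Fix an isomorphism $\epsilon:\Delta_w*\nabla_{w^{-1}}\simeq\delta$. Morphisms $\alpha:\Phi A\to A$ and $\alpha':\Phi'A'\to A'$ define an endomorphism of a perfect complex:
\begin{equation}\label{E:phi}
\begin{aligned}
R\Gamma(G/P,A\otimes A')&\overset{\epsilon}{\simeq}R\Gamma\bigl(G/P,(A*\Delta_w)\otimes(A'*\nabla_w)\bigr)\\
&\xrightarrow{F^*}R\Gamma(G/P,\Phi A\otimes\Phi'A')\\
&\xrightarrow{\alpha\otimes\alpha'}R\Gamma(G/P,A\otimes A').
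\end{aligned}
\end{equation}
Denote its trace by $\langle A,A'\rangle\in\La$. This pairing is invariant under $G^F$.

\begin{Def}
A \emph{Weil object} is a pair $(A,\alpha)$ with $A\in\cD_\cL^0$ and $\alpha$ an isomorphism. A \emph{dual Weil object} is such a pair $(A',\alpha')$ with $A'\in\cD^0_{\cL^{-1}}$. The \emph{Kazhdan--Laumon representation} $V=V_{\theta,w}$ is the free $\La$-module on the isomorphism classes of Weil objects, modulo the elements that pair to zero with all dual Weil objects.
\end{Def}

By Proposition \ref{P:whit}, each $\cW_\psi$ with $\psi\in\Psi$ admits the structure of a Weil object or of a dual Weil object, according to its twist. We fix such structures. The relevant orbit is an affine space, so $R\Gamma(G/P,\cW_\psi\otimes\cW_{-\psi})\simeq\La$. Since \eqref{E:phi} is then an automorphism of $\La$,
\begin{equation}\label{E:unit}
\langle\cW_\psi,\cW_{-\psi}\rangle\in\La^\times .
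\end{equation}

\begin{Rem}\label{R:compare}
In case (A) with $\La=\qlb$ we recover the representation of \cite[\S4.3.2]{BP}. Only perverse objects are used there. This makes no difference, since Theorem \ref{T:main} shows that translates of Whittaker sheaves generate on both sides of the pairing. The complex $R\Hom(A,DA')$ used there is dual to the compactly supported cohomology of $A\otimes A'$. We have oriented Frobenius so that $w=1$ gives Grothendieck's formula, as \cite[\S4.3.1]{BP} requires. Finally, we integrate over $G/B$ instead of $G/U$, as in \cite[\S7.2]{BP}. This changes the pairing by a nonzero constant and replaces division by $|T^{F_w}|$.
\end{Rem}

\subsection{Trace functions}
Let $K$ be a kernel whose twists satisfy $F^*\cL'\simeq\cL$. Then $\lambda^*K$ descends to a $G^F$-equivariant complex $K^\flat$ on $G/P$. Put
\[
\cT(K)=R\Gamma(G/P,K^\flat),\qquad\Phi_K(A)=F^*(A*K).
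\]
The functor $\Phi_K$ is given by the twisted complex $K(h^{-1}F(g))$ on $G/P\times G/P$, whose restriction to the diagonal is $K^\flat$. A morphism $\alpha:\Phi_KA\to A$ is the same as a morphism from this complex to $DA\boxtimes A$. Restrict it to the diagonal, evaluate $DA$ on $A$, and integrate. The result is the \emph{trace function} of \cite[\S6.2]{BP},
\[
t(A)=t(A,\alpha):\ \cT(K)\to\La .
\]
It is linear in $\alpha$ and compatible with translations by $G^F$.

The Deligne--Lusztig variety $X_w=\{gP:\lambda(g)\in PwP\}$ is smooth of dimension $d$. Let $j$ be its embedding in $G/P$. Since $\lambda$ is \'etale, the kernels occurring in $\Phi$ and $\Phi'$ satisfy
\[
\Delta_w^\flat=j_!\cF_\theta^{-1}[d],\qquad\nabla_w^\flat=j_*\cF_\theta[d].
\]
Here $\cF_\theta$ is the local system associated with $\theta$ and the usual $Z^{F_w}$-covering of $X_w$; the formulas fix its normalization. In case (B) we define $R_{\theta,w}$ as before. It is Lusztig's induction of a linear character from a twisted Levi subgroup.

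By Verdier duality, the trace functions of $(A,\alpha)$ and $(A',\alpha')$ are elements
\[
t(A)\in H:=H^d(X_w,\cF_\theta),\qquad t(A')\in H':=H^d_c(X_w,\cF_\theta^{-1}).
\]
Let $(\ ,\ ):H\times H'\to\La$ be the Poincar\'e pairing. For a $\La[G^F]$-module $M$, let $M_\Wh$ be the submodule generated by all $e_\psi M$ with $\psi\in\Psi$. Call $M$ \emph{negligible} if $M_\Wh=0$.

\begin{Thm}\label{T:main}
The following holds in cases (A) and (B), for every $\La$ and $\theta$.

1) The trace functions of Weil objects span $H_\Wh$, and those of dual Weil objects span $H'_\Wh$. The map $t$ induces an isomorphism
\[
V\simeq H_\Wh\big/\bigl(H_\Wh\cap(H'_\Wh)^\perp\bigr).
\]

2) For $\psi\in\Psi$, the module $e_\psi V$ is free of rank one on the class of $\cW_\psi$. These classes generate $V$ over $\La[G^F]$, and $V$ has no nonzero negligible submodule.

3) Let $\La$ be a field. Then $V$ is semisimple and multiplicity free. Its summands are the non-negligible composition factors of $H^*(X_w,\cF_\theta)$. If the centre of $G$ is connected, $V$ is absolutely irreducible.

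4) In case (A), let $\theta$ be quasi-regular over $\kappa$. Then $t$ is an isomorphism of $V$ onto $H=H^d_c(X_w,\cF_\theta)$, and this module is free over $\La$.
\end{Thm}

For $\La=\qlb$, part 4) is the isomorphism obtained conditionally in \cite[\S7.2]{BP}.

\medskip\noindent{\bf Example.} Let $G=GL_2$, $P=B$, $w=1$ and $\theta=1$. Then $H_\Wh$ consists of the functions on $\mathbb P^1(\fq)$ with sum zero. Over $\qlb$, $V$ is the Steinberg representation. Over $\flb$ with $\ell\mid q+1$, the constants form the radical, and $V$ is a cuspidal representation of dimension $q-1$.

\section{Trace formula}\label{S:trace}

\subsection{Formula}
In this section the objects need not lie in $\cD^0$, and the morphisms need not be invertible.

\begin{Thm}\label{T:trace}
There is a unit $c\in\La^\times$ such that
\[
\langle A,A'\rangle=c\cdot\bigl(t(A),t(A')\bigr)
\]
for all $A\in\cD_\cL(G/P)$, $A'\in\cD_{\cL^{-1}}(G/P)$ and all $\alpha:\Phi A\to A$, $\alpha':\Phi'A'\to A'$.
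\end{Thm}

Rescaling $\epsilon$ makes $c=1$.

\subsection{Traces of integral transforms}
An \emph{integral transform} from $Y$ to $Y'$ is a complex on $Y\times Y'$, twisted if necessary. It acts by pull-back, tensor product and $!$-direct image. Morphisms and adjunctions of transforms are always meant at the level of these complexes.

For a transform $\Theta$ from $Y$ to itself, put $\Tr(\Theta)=R\Gamma_c(Y,\Theta|_{\rm diag})$. Base change identifies $\Tr(RL)$ with $\Tr(LR)$. In the language of \cite{PS}, transforms form a bicategory with shadow $\Tr$.

Let $R$ be a transform from $Y$ to $Y'$ with a left adjoint $L$, and let $\beta:\Theta'R\to R\Theta$ be a morphism. The unit, $\beta$ and the counit give a map
\begin{equation}\label{E:tr}
\tr(R):\ \Tr(\Theta')\to\Tr(\Theta'RL)\to\Tr(R\Theta L)\simeq\Tr(\Theta LR)\to\Tr(\Theta).
\end{equation}
We use three facts.

(i) The construction respects composition: $\tr(R_2R_1)=\tr(R_1)\circ\tr(R_2)$ \cite[Proposition 7.5]{PS}.

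(ii) Smooth pull-back and proper direct image have their usual left adjoints. A complex $A$ on $Y$, viewed as a transform from a point to $Y$, has left adjoint $DA$; see \cite{LZ} and \cite[\S3]{HS}. The unit is the map from the constant sheaf on the diagonal to $DA\boxtimes A$ given by $\mathrm{id}_A$. The counit is evaluation followed by integration. Substituting these in \eqref{E:tr} gives $\tr(A)=t(A)$. The same description gives $t(A\boxtimes A')=t(A)\otimes t(A')$.

(iii) Let $\Theta=F^*$, so that $\Tr(\Theta)=\La[Y^F]$. For a morphism $F^*M\to M$, the value of $t(M)$ at $y\in Y^F$ is by definition the Lefschetz--Verdier local term \cite[1.2.2]{Va}. It equals the trace on the stalk $M_y$, because Frobenius is contracting at $y$ \cite[Theorem 2.1.3]{Va}.

\subsection{Proof of Theorem \ref{T:trace}}
Let $Y=G/P\times G/P$, with twist $\cL\boxtimes\cL^{-1}$, and let $\Theta=\Phi\boxtimes\Phi'$. Restriction to the diagonal of $Y$ is not among the transforms in (ii), so we move the diagonal by the group. Consider
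\[
Y\xleftarrow{\ a\ }G\times G/P\xrightarrow{\ \pr\ }G,\qquad a(g,\xi)=(g\xi,\xi).
\]
The map $a$ is smooth and trivializes the twist, and $\pr$ is proper. So the matrix coefficient transform $m=\pr_!a^*$ of \cite[\S3.3]{BP} has the left adjoint $m^L=a_!\pr^*[2\dim P]$.

The isomorphism $\epsilon$ gives
\[
\int_{h\in G/P}\Delta_w(h_1^{-1}gh)\otimes\nabla_w(h_2^{-1}h)\simeq\delta(h_1^{-1}gh_2).
\]
That is, $m$ is unchanged by precomposition with convolution by $\Delta_w\boxtimes\nabla_w$. Also $m$ commutes with $F^*$, since $F$ is a universal homeomorphism. We obtain an isomorphism of transforms $F^*m\simeq m\Theta$.

For $M=m(A\boxtimes A')$ this gives a morphism $F^*M\to M$, whose stalk at $1\in G$ is \eqref{E:phi}. By (i), (ii) and (iii),
\begin{equation}\label{E:gamma}
\langle A,A'\rangle=t(M)(1)=\bigl(t(A)\otimes t(A')\bigr)(\gamma),\qquad\gamma=\tr(m)(1).
\end{equation}
Put $\cG=j_!\cF^{-1}_\theta[d]$. Then $\gamma$ is an element of $H^0(Y,\cG\boxtimes D\cG)$, and it does not depend on $A$ or $A'$.

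It remains to identify $\gamma$. The first two arrows of \eqref{E:tr} come from a morphism of complexes on $G$,
\[
\La_{G^F}\longrightarrow(m\Theta m^L)|_{\rm diag}.
\]
The value of the target at $g$ is $\int_{\xi,\xi'}\Theta(a(g,\xi),a(g,\xi'))[2\dim P]$. The counit of $m$ is the composite of the counits for $\pr$ and for $a$. The first of these restricts the integral to $\xi=\xi'$. It is again a morphism of complexes on $G$, with target $\pr_*a^!(\cG\boxtimes D\cG)$. The second is $a_!a^!\to\mathrm{id}$.

Thus $\gamma$ comes from a morphism $\La_{\{1\}}\to\pr_*a^!(\cG\boxtimes D\cG)$. On $\{1\}\times G/P$ the map $a$ is the diagonal embedding $i:G/P\to Y$. By base change, $\gamma$ is obtained by forgetting supports from an element
\[
c\in H^0\bigl(G/P,i^!(\cG\boxtimes D\cG)\bigr)=\operatorname{End}(\cG)=H^0(X_w,\La).
\]

The whole construction is equivariant under $G^F$, acting on $G$ by conjugation and on $G/P$ by translation. Hence the locally constant function $c$ is $G^F$-invariant. The group $G^F$ is transitive on the components of $X_w$, because $\lambda^{-1}(PwP)$ is a $G^F$-torsor over the connected variety $PwP$. So $c\in\La$.

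The class of $\mathrm{id}_\cG$ is the coevaluation for the duality between $R\Gamma(\cG)$ and $R\Gamma(D\cG)$. Therefore \eqref{E:gamma} is the required formula, after a constant sign is absorbed into $c$. Finally, $c$ is a unit by \eqref{E:unit}. \qed

\subsection{General kernels}
Let $X$ be proper, and let $\Theta$ be an integral transform on $X$ over $\qlb$. The conjecture of \cite[\S6.3]{BP} concerns morphisms $A_1\to\Theta A_1$ and $\Theta A_2\to A_2$. It predicts that, if $\Theta$ is admissible, the trace on $R\Hom(A_1,A_2)$ is a bilinear pairing of the two trace functions. This already fails for $X=\mathbb P^1$.

First let $\Theta$ be the identity. Admissibility asks that a certain map $H^0(X)\to H_0(X)$ be bijective. That map is multiplication by the self-intersection number of the diagonal, which is $2$, so $\Theta$ is admissible. The trace functions lie in one-dimensional spaces. The conjecture would thus make the Euler form $\chi(R\Hom(A_1,A_2))$ have rank at most one. Two distinct skyscraper sheaves already give rank two.

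Next let $\Theta=F^*$. This is even strictly admissible in the sense of \cite{BP}, since the graph of $F$ is transversal to the diagonal. Let $A_1$ be the skyscraper at a rational point. Let $A_2$ be the constant sheaf on $X\setminus X^F$, extended by zero. Then $t(A_2)=0$ by (iii). On the other hand, $R\Hom(A_1,A_2)$ has one-dimensional cohomology in degrees $1$ and $2$, on which $F^*$ acts by $1$ and $q$. The trace is $q-1\ne0$. In particular, the orientation of Frobenius in Remark \ref{R:compare} matters.

\section{A vanishing theorem}\label{S:van}

\subsection{Statement}
The Lang map is a $G^F$-torsor over $G$. It therefore attaches to a finitely generated $\La[G^F]$-module $S$ a locally constant sheaf $\cS$ on $G$. This sheaf is equivariant for the twisted conjugation $g\mapsto h^{-1}gF(h)$. Equivalently, $\cS(hg)\simeq\cS(gF(h))$. So for every complex $C$ on $G$,
\begin{equation}\label{E:central}
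C\star\cS\simeq\cS\star F_!C .
\end{equation}

In the rest of this section $\La=\kappa$ is a field. We may and do assume that it is algebraically closed. For $y\in W$, let $n_S(y)$ be the Euler characteristic of $R\Gamma_c(\dot yU,\cS)$. In this section $\cA_\psi$ denotes the restriction of that sheaf to $U_I^-$, extended by zero to $G$.

\begin{Thm}\label{T:van}
Let $I$ be any set of simple roots. Suppose that
\begin{equation}\label{E:num}
\sum_{z\in W_I}(-1)^{l(z)}n_S(zy)=0\qquad\text{for all }y\in W.
\end{equation}
Then $\cA_\psi\star C\star\cS=0$ for every left $U$-equivariant complex $C$ on $G$.
\end{Thm}

Until the end of the proof, kernels are taken with respect to $B$. Let $r=\dim T$, and put $h(A)=R\Gamma_c(G,A\otimes\cS)$ for $A\in\cD_\cL(G/B)$.

\subsection{Bounds on cohomology}

\begin{Lem}\label{L:bounds}
Let $b=2\dim U+r$. For every $y$ and every twist, $h(\Delta_y)$ lies in degrees $\ge b$ and $h(\nabla_y)$ lies in degrees $\le b+r$.
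\end{Lem}

\begin{proof}
We first recall why $\cT(\Delta_y)$ lies in degrees $\ge0$ whenever it is defined. If $y$ has minimal length in its $F$-conjugacy class, then $X_y$ is affine \cite[Theorem 1.3]{He}, and Artin's theorem applies. Any $y$ can be brought to minimal length by steps $y\mapsto y'=syF(s)$ that do not increase length \cite{GKP,HN}.

A change of variables gives $\cT(\Delta_s*K)\simeq\cT(K*\Delta_{F(s)})$. So a step preserving length preserves $\cT(\Delta_y)$. For a step lowering length,
\[
\cT(\Delta_y)\simeq\cT(\Delta_{y'}*\Delta_{F(s)}*\Delta_{F(s)}).
\]
The stalks of $\Delta_s*\Delta_s$ show that it is either $\delta$ or glued from $\delta$, $\Delta_s$ and $\Delta_s[-1]$. Induction on length proves the claim. By duality, $\cT(\nabla_y)$ lies in degrees $\le0$.

Now let $K=\Delta_y$ or $\nabla_y$. The complex $\lambda^*K$ is right $B$-equivariant with some twist. If this twist is nontrivial, then $R\Gamma_c(G,\lambda^*K)=0$. Otherwise $R\Gamma_c(G,\lambda^*K)$ is glued from the complexes $\cT(K)\otimes H^i_c(B)[-i]$, with $b\le i\le b+r$. In either case it satisfies the stated bound.

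It is also a perfect complex over the self-injective algebra $\kappa[G^F]$. It can therefore be represented by projective modules placed in the same range of degrees. The lemma follows, since $h(K)=R\Gamma_c(G,\lambda^*K)\otimes^L_{\kappa[G^F]}S$.
\end{proof}

The next lemma rests on the familiar fact that averaging a Whittaker sheaf gives a tilting sheaf; compare \cite{BY}.

\begin{Lem}\label{L:tilt}
There is an integer $b'$ with the following property. For every twist and every $y$ minimal in $W_Iy$, the complex $h(\cW^0*\Delta_y)$ lies in degrees $\ge b'$ and $h(\cW^0*\nabla_y)$ lies in degrees $\le b'+r$.
\end{Lem}

\begin{proof}
Let $\kappa_U$ be the constant sheaf on $U$, and put
\[
\Pi=\kappa_U\star\cW^0[2\dim U-\dim U_I^-].
\]
This object is left $U$-equivariant and supported on $Q/B$. For $z\in W_I$ we have
\[
\Pi_{\dot z}[-l(z)]\simeq R\Gamma(G/B,\Pi\otimes\Delta_z)\simeq(\cW^0*\Delta_{z^{-1}})_1[-\dim U_I^-]\simeq\kappa .
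\]
The second isomorphism uses the left $U$-equivariance of $\Delta_z$, and the third is Proposition \ref{P:whit}(1). So $\Pi$ is glued from the $\Delta_z$, $z\in W_I$.

Let $w_I$ be the longest element of $W_I$. Then $\Pi\simeq\Pi*\nabla_{w_I}$, and $\Delta_z*\nabla_{w_I}\simeq\nabla_{zw_I}$. So $\Pi$ is also glued from the $\nabla_z$, $z\in W_I$. It follows that $\Pi*\Delta_y$ is glued from the $\Delta_{zy}$, and $\Pi*\nabla_y$ from the $\nabla_{zy}$.

Finally, $\cS(ug)\simeq\cS(gF(u))$ gives $h(\kappa_U\star A)\simeq h(A)[-2\dim U]$ for right $U$-equivariant $A$. Now apply Lemma \ref{L:bounds}.
\end{proof}

\subsection{Proof of Theorem \ref{T:van}}
Put $N=\kappa_U\star\cS\simeq\cS\star\kappa_U$ and $E=\cA_\psi\star N$. Up to shift, $C\simeq\kappa_U\star C$. By \eqref{E:central}, the complex in the theorem is then a shift of $E\star F_!C$. So it suffices to prove that $E=0$.

\emph{Step 1: Euler characteristics.} The complex $N$ is equivariant under $U\times U$ and under twisted conjugation by $T$. On $\dot yT$ the latter action is translation through a Lang isogeny. So the cohomology sheaves of $N|_{\dot yT}$ are glued from Kummer sheaves, and the alternating sum of their ranks is $n_S(y)$. Thus $N$ is glued from shifts of the $\Delta_y$ with various twists. The signed number of occurrences of $\Delta_y$ is $(-1)^{l(y)}n_S(y)$.

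Let $y$ be minimal in $W_Iy$, and let $z\in W_I$. Then
\[
\cA_\psi\star\Delta_{zy}[\dim U_I^-]\simeq\cW^0_\psi*\Delta_{zy}\simeq\cW^0_\psi*\Delta_y,
\]
which is a shifted rank one sheaf on $U'\dot yB$. Hence $E$ is supported on the union of these sets. By equivariance, it suffices to show that all the restrictions $E_y=E|_{\dot yT}$ vanish. The cohomology sheaves of $E_y$ are glued from Kummer sheaves. By \eqref{E:num}, the alternating sum of their ranks is zero.

\emph{Step 2: concentration in one degree.} We use induction on $l(y)$. Let $\cL$ be the right twist of $\cW^0_{-\psi}*\Delta_y$; it can be any Kummer sheaf. Integrate over $U'\dot yTU$, first along $U$ and then along $U'$. Since $N$ is left $U_Q$-equivariant, we get
\begin{equation}\label{E:mellin}
h(\cW^0_{-\psi}*\Delta_y)\simeq R\Gamma_c(T,E_y\otimes\cL)[k_y],
\end{equation}
where the integer $k_y$ does not depend on $\cL$.

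By induction and Proposition \ref{P:whit}(1), $h(\cW^0_{-\psi}*\Delta_{y'})=0$ for all $y'<y$ and all twists. The cone of $\Delta_y\to\nabla_y$ is glued from shifts of such $\Delta_{y'}$. Hence
\[
h(\cW^0_{-\psi}*\Delta_y)\simeq h(\cW^0_{-\psi}*\nabla_y).
\]
By Lemma \ref{L:tilt} and \eqref{E:mellin}, all the complexes $R\Gamma_c(T,E_y\otimes\cL)$ lie in one fixed interval of degrees $[k,k+r]$.

Suppose that $E_y\ne0$. Let $i_0\le i_1$ be the lowest and highest degrees of its nonzero cohomology sheaves. A local system on $T$ has compactly supported cohomology only in degrees from $r$ to $2r$. For some $\cL$, the sheaf $\mathcal H^{i_0}(E_y)\otimes\cL$ has a nonzero constant subsheaf, and then $H_c^{i_0+r}(T,E_y\otimes\cL)\ne0$. For some $\cL$, the sheaf $\mathcal H^{i_1}(E_y)\otimes\cL$ has a nonzero constant quotient, and then $H_c^{i_1+2r}(T,E_y\otimes\cL)\neq0$.

Thus $k\le i_0+r$ and $i_1+2r\le k+r$, which forces $i_0=i_1$. By Step 1 the only cohomology sheaf of $E_y$ has rank zero, a contradiction. \qed

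\subsection{The numerical condition}
Let $\rho_y=\sum_\theta R_{\theta,y}$, the sum being over all $\qlb$-valued characters of $T^{F_y}$. This is the character of the perfect $\mathbb Z_\ell[G^F]$-complex $R\Gamma_c(\lambda^{-1}(\dot yU),\mathbb Z_\ell)$. It depends only on the $F$-conjugacy class of $y$ \cite[\S1]{DL}. For $F$-stable $I$,
\begin{equation}\label{E:GG}
\sum_{z\in W_I}(-1)^{l(z)}\rho_z=\frac{|W_I|}{|\Psi_I|}\sum_{\psi\in\Psi_I}\operatorname{Ind}_{U'^F}^{G^F}\chi_\psi .
\end{equation}
When $W_I=W$ and the centre is connected, this is the formula of Deligne and Lusztig for the Gelfand--Graev character \cite[10.7]{DL}. The case of a disconnected centre follows by restriction from a regular embedding. The case of general $I$ follows by Harish-Chandra induction.

Pairing \eqref{E:GG} with the ordinary or Brauer character of $S$ gives
\begin{equation}\label{E:count}
\sum_{z\in W_I}(-1)^{l(z)}n_S(z)=\frac{|W_I|}{|\Psi_I|}\sum_{\psi\in\Psi_I}\dim e_\psi S .
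\end{equation}

We return to the set $I$ fixed in \S\ref{ss:whit}.

\begin{Cor}\label{C:van}
Let $S$ be a negligible $\kappa[G^F]$-module. In case (B), assume also that $e_{\psi'}S=0$ whenever $\psi'\in\Psi_{I'}$ and the type of $I'$ strictly dominates $\mu$. Then $\cW\star\cS=0$.
\end{Cor}

\begin{proof}
Up to shift, $\cW=\cA_\psi\star\pi_!\Delta_x$. So by Theorem \ref{T:van} it suffices to check \eqref{E:num}. In case (A) it follows at once from \eqref{E:count}.

In case (B), $f(y)=(-1)^{l(y)}n_S(y)$ is a class function on the symmetric group. By \eqref{E:count}, it is orthogonal to the permutation characters of the Young subgroups of all types $\nu\ge\mu$. By Young's rule, these have the same span as the irreducible characters labelled by $\nu\ge\mu$. The latter are exactly the irreducible characters with nonzero $W_I$-invariants. So $f$ is a combination of characters without $W_I$-invariants, and $\sum_{z\in W_I}f(zy)=0$ for all $y$.
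\end{proof}

\section{Proof of the main theorems}\label{S:proof}

\subsection{Whittaker vectors in Deligne--Lusztig cohomology}
The ring $\La$ is again arbitrary. In case (A) the next lemma is a theorem of Dudas \cite{Du}; another proof is in \cite{Et1}.

\begin{Lem}\label{L:dudas}
Let $K=\Delta_w$ or $\nabla_w$. Then $e_\psi\cT(K)\simeq\La$, placed in degree zero, for every $\psi\in\Psi$. In case (B), $e_{\psi'}\cT(K)=0$ if $\psi'\in\Psi_{I'}$ and the type of $I'$ strictly dominates $\mu$.
\end{Lem}

\begin{proof}
Filter $G/P$ by the $U'$-orbits $O=U'\dot yP/P$. Let $k$ be the dimension of the stabilizer of $\dot yP$, which is a connected unipotent group. Then
\[
R\Gamma_c(O,K^\flat)[-2k]\simeq\int_{u\in U'}K\bigl(\dot y^{-1}\lambda(u)F(\dot y)\bigr).
\]
Push forward along the Lang map of $U'$. One of the idempotents $e_{\pm\psi}$, the same for all orbits, cuts out the summand
\[
\int_{v\in U'}\cA_\psi(v)\otimes K\bigl(\dot y^{-1}v^{-1}F(\dot y)\bigr).
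\]
Integrate first over the cosets of the stabilizer. If $O$ is not relevant, the result is zero. If $O$ is the relevant orbit, the result is the stalk of $\cW*K$ at $F(\dot x)$, shifted by $[-\dim O-2k]$. By Proposition \ref{P:whit} this is $\La[-2k]$.

For $I'$ the computation is the same, and no orbit is relevant.
\end{proof}

Translation by $u\in U'^F$ multiplies the Weil structure of $\cW_\psi$ by $\chi_\psi(u)^{-1}$. Hence $t(\cW_\psi)\in e_\psi H$. This module is free of rank one by Lemma \ref{L:dudas}. By Theorem \ref{T:trace} and \eqref{E:unit},
\begin{equation}\label{E:basis}
t(\cW_\psi)\text{ is a basis of }e_\psi H .
\end{equation}
The same holds for $H'$.

\subsection{The span of the trace functions}\label{ss:span}

\begin{Prop}\label{P:span}
For every Weil object, $t(A)\in H_\Wh$. For every dual Weil object, $t(A')\in H'_\Wh$.
\end{Prop}

\begin{proof}
We treat $A$, with $K=\Delta_w$. The argument for $A'$ is the same, with $K=\nabla_w$.

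Suppose first that $\La$ is a field or a finite ring. Let $\Omega$ be the injective hull of the $\La$-module $\kappa$. Since $\cT(K)$ is perfect over $\La$,
\[
H^0\cT(K\otimes^L\Omega)=\Hom_\La(H,\Omega).
\]
This contains the negligible submodule $S_0=\Hom_\La(H/H_\Wh,\Omega)$. Homomorphisms to $\Omega$ separate points, so it suffices to show that $S_0$ annihilates $t(A)$.

Pull back $\tau_{\le0}\cT(K\otimes^L\Omega)$ along the inclusion of $S_0$ into $H^0$. This gives a morphism $f:C\to\cT(K\otimes^L\Omega)$ of bounded complexes of $\La[G^F]$-modules, with $H^0(C)=S_0$. By Lemma \ref{L:dudas}, every composition factor $S$ of $H^*(C)$ satisfies the hypotheses of Corollary \ref{C:van}.

View $\cT$ as a functor from kernels to the derived category of $\La[G^F]$-modules. It first restricts the $P\times P$-equivariance to the graph of $F$. It then takes the direct image from the quotient stack of $G$ by this graph, which is $G^F\backslash G/P$, to the classifying stack of $G^F$. So it has a left adjoint, given by pull-back followed by $!$-averaging over $P$. This adjoint sends $C$ to the kernel
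\[
K_C=\delta\star\cC[2\dim P],
\]
where $\cC$ is the complex on $G$ attached to $C$ by the Lang map. By \eqref{E:central}, it does not matter on which side we average. Note that $A*K_C\simeq A\star\cC[2\dim P]$.

For each composition factor $S$ as above, $\cW*K_S=0$ by Corollary \ref{C:van}. Since $A\in\cD_\cL^0$, we get $A*K_S=0$. Hence $A*K_C=0$.

By adjunction, $f$ factors as $C\to\cT(K_C)\to\cT(K\otimes^L\Omega)$. Consider the composite of the second arrow with $t(A)\otimes\Omega$. By the construction of trace functions, it is induced by the morphism
\[
\Phi_{K_C}A\to\Phi_KA\otimes^L\Omega\xrightarrow{\ \alpha\ }A\otimes^L\Omega .
\]
The source of this morphism is zero. So $(t(A)\otimes\Omega)\circ f=0$, and on $H^0$ this says that $S_0$ annihilates $t(A)$.

Now let $\La=\cO$, with maximal ideal $\mathfrak m$. For each $k$, the module $H/\mathfrak m^kH$ embeds in the cohomology with coefficients in $\cO/\mathfrak m^k$. By the finite case and \eqref{E:basis}, $t(A)\in H_\Wh+\mathfrak m^kH$ for all $k$. Since $H$ is finitely generated, $t(A)\in H_\Wh$.
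\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

1) By \eqref{E:basis} and Proposition \ref{P:span}, the trace functions span $H_\Wh$ and $H'_\Wh$. The description of $V$ then follows from Theorem \ref{T:trace}.

2) By 1) and \eqref{E:basis}, the class of $\cW_\psi$ spans $e_\psi V$, and these classes generate $V$. The class has zero annihilator by \eqref{E:unit}. A negligible submodule of $V$ is orthogonal to every $e_\psi H'$, hence to $H'_\Wh$. It is therefore zero.

3) Suppose first that the centre is connected. Then $T^F$ is transitive on $\Psi$. By 2), a nonzero submodule of $V$ contains one of the lines $e_\psi V$. It thus contains all of them and equals $V$. An endomorphism of $V$ is determined by its action on one such line, so $V$ is absolutely irreducible. This covers case (B).

In case (A) with arbitrary centre, the group $T_{\rm ad}^F$ is transitive on $\Psi$, where $T_{\rm ad}$ is the torus of the adjoint group. It acts on $G$ by automorphisms that commute with $F$, preserve $B$ and fix $T$ pointwise. These preserve the twists and the kernels $\Delta_w,\nabla_w$ up to isomorphism. So they preserve the isomorphism class of $V$, and that of its socle. By 2), the socle contains some line $e_\psi V$. It therefore contains all of them, and $V$ is semisimple.

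No summand of $V$ is negligible, and $\dim e_\psi V=1$, so $V$ is multiplicity free. By Lemma \ref{L:dudas}, for each $\psi$ exactly one composition factor of $H^*(X_w,\cF_\theta)$ is not killed by $e_\psi$. That factor must occur in the subquotient $V$.

4) By Lemma \ref{L:braid}, $\Delta_w=\nabla_w$. So cohomology with and without compact supports agree. Over $\kappa$ it is concentrated in degree $d$, by the proof of Lemma \ref{L:bounds}. Hence $H$ and $H'$ are free over $\La$, commute with reduction to $\kappa$, and are perfectly paired.

By 1) and Nakayama's lemma, it remains to show that $H=H_\Wh$ and $H'=H'_\Wh$ when $\La=\kappa$. In the proof of Proposition \ref{P:span}, Lemma \ref{L:zero}(1) now gives $K_C=0$. Then $f=0$, so $S_0=0$, as required. \qed

\subsection{Proof of Theorem \ref{T:intro}}
Parts 1) and 2) are contained in Theorem \ref{T:main}. Let $S$ be a generic irreducible module. It is a composition factor of a Gelfand--Graev module. By \eqref{E:GG}, reduced modulo $\ell$ if necessary, $S$ occurs in some $R_{\theta,w}$. By Theorem \ref{T:main}(3), it is a summand of $V_{\theta,w}$. \qed

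\subsection{Proof of Theorem \ref{T:gl}}
Irreducibility is part of Theorem \ref{T:main}(3). For the second assertion we use the known classification, in the following form.

Let $\nu$ range over the partition-valued functions on the set of Frobenius orbits $s\subset\overline{\mathbb F}_q^{\,\times}$ with $\sum_s|s|\,|\nu(s)|=n$. Write $\nu'\ge\nu$ if, for every $s$, the partition $\nu'(s)$ has the same size as $\nu(s)$ and dominates it. The orbits $s$ define a linear character of the twisted Levi subgroup
\[
\prod_{s,i}GL_{\nu(s)_i}(\mathbb F_{q^{|s|}}).
\]
This gives a triple $(P,w,\theta)$ as in case (B). Write $R_\nu$ and $V_\nu$ for the corresponding $R_{\theta,w}$ and $V_{\theta,w}$. We use two facts.
\begin{itemize}
\item The ordinary irreducible characters can be labelled $\chi_\nu$ so that $\pm R_\nu$ is $\chi_\nu$ plus a sum of $\chi_{\nu'}$ with $\nu'>\nu$. This is Green's classification in the form given in \cite{LS}, combined with Young's rule.
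\item The irreducible modules over $\flb$ can be labelled $D_\nu$, with $\nu$ supported on elements of order prime to $\ell$. For such $\nu$, the reduction of $\chi_\nu$ is $D_\nu$ plus a sum of $D_{\nu'}$ with $\nu'>\nu$. This is due to Dipper and James \cite{DJ,Ja}; see also \cite{BDK}.
\end{itemize}
Invert these unitriangular relations. For every irreducible module $S$ over $\La$ we find $\nu$ and integers $m_{\nu'}$ such that
\begin{equation}\label{E:triang}
[S]=\pm R_\nu+\sum_{\nu'>\nu}m_{\nu'}R_{\nu'}
\end{equation}
in the Grothendieck group of $\La[G^F]$-modules.

Let $\mu$ and $\Psi$ be attached to the parabolic subgroup of $\nu$. If $\nu'>\nu$, the type of the parabolic subgroup of $\nu'$ strictly dominates that of $\nu$. So $\mu$ strictly dominates its transpose. By Lemma \ref{L:dudas}, every irreducible module occurring in $R_{\nu'}$ is negligible with respect to $\Psi$.

Now discard all negligible irreducible modules from \eqref{E:triang}. By Theorem \ref{T:main}(3), the right side becomes $\pm[V_\nu]\neq0$. The left side becomes $[S]$ or $0$. Hence $S\simeq V_\nu$. \qed

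\end{document}
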